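\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\bS}{\mathbb S}
\newcommand{\bK}{\mathbb K}
\newcommand{\wG}{\widetilde G}
\newcommand{\wK}{\widetilde K}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}

\begin{document}

\title{On the complemented subspace problem for $\ell_\infty/c_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

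\begin{abstract}
It is consistent that the complex space $\ell_\infty/c_0$ is a direct sum of two subspaces, neither of which is isomorphic to a $C(K)$-space, a Banach lattice or a $C^*$-algebra. In the same model, vector bundles over finite complexes give complemented subspaces of real and complex $\ell_\infty/c_0$ which are classified up to isomorphism by reduced topological $K$-theory.
\end{abstract}

\maketitle

\section{Introduction}

Terminology is collected in Section 2. A Banach space is called a \emph{$\cC$-space} if it is isomorphic to some $C(K)$. Plebanek and Salguero Alarc\'on \cite{PS1} showed that, under $\mathfrak p=\mathfrak c$, even a twisted sum of $c_0$ and $c_0(\mathfrak c)$ may fail to be a $\cC$-space. By related methods they found a complemented subspace of a $C(K)$-space which is not a $\cC$-space \cite{PS2}; it is not even isomorphic to a Banach lattice \cite{HMST}. The compact space in that example is built for the purpose, and one would like to know whether the same can happen inside a classical space.

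We consider $\ell_\infty/c_0=C(\beta\omega\sm\omega)$, whose complemented subspaces were first studied by Leonard and Whitfield \cite{LW}. Drewnowski and Roberts \cite{DR} proved that under {\sf CH} this space is primary: in every decomposition, one summand is isomorphic to the whole space. Their argument breaks down in other models \cite{BK,Dow}; see \cite{KRP} for operators on $\ell_\infty/c_0$ and \cite{AK} for a recent account of primariness. One may ask for much less than primariness.

\begin{problem}\label{problem}
Let $\ell_\infty/c_0=X\oplus Y$. Must $X$ and $Y$ be $\cC$-spaces? Must at least one of them be a $\cC$-space?
\end{problem}

We show that, for complex scalars, both questions consistently have a negative answer. If {\sf ZFC} is consistent, then so is the existence of a complex Banach space $Z$ such that
\[\ell_\infty/c_0\simeq Z\oplus\overline Z\qquad\text{and}\qquad Z\not\simeq\overline Z,\]
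where $\overline Z$ is the complex conjugate of $Z$ (Theorem \ref{main}). Neither summand can be isomorphic to a $C(K)$-space, a Banach lattice or a $C^*$-algebra. In view of \cite{DR}, the second question is undecidable.

The space $Z$ comes from the Hopf bundle over the sphere. In fact, in one model and for both fields of scalars, we attach to every vector bundle $e$ over a connected finite complex a complemented subspace $Z(e)$ of $\ell_\infty/c_0$. The assignment respects direct sums and conjugation, and two nonzero bundles over the same complex give isomorphic Banach spaces exactly when they are stably equivalent (Theorem \ref{classification}). It follows that in this model $\ell_\infty/c_0$ is not primary, has roots of every order other than itself, and carries infinitely many complex structures. We do not decide Problem \ref{problem} for real scalars.

The closest earlier result is topological: Dow and Shelah \cite{DS} proved that $\beta\omega\sm\omega$ can be the union of two closed sets meeting in one point, neither homeomorphic to $\beta\omega\sm\omega$. Like them, we force with partial functions modulo finite sets, a method due to Veli\v ckovi\'c \cite{Ve} and developed by Shelah and Stepr\=ans \cite{SS}. Our functions take values in a continuum, and the final model remembers them only asymptotically. The analysis of operators in Section 4 borrows the use of tree-like families from \cite{Ve,Fa}, and a way of coding witnesses into an open graph from Moore \cite{Mo} and De Bondt, Farah and Vignati \cite{DFV}. The first space not isomorphic to its conjugate is due to Bourgain \cite{Bo}, and $K$-theory was used to distinguish Banach spaces by Gowers and Maurey \cite{GM}.

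\section{Preliminaries}

\subsection{$\cC$-spaces and conjugates}\label{conj}
We write $E=\ell_\infty/c_0$ and do not distinguish between a bounded sequence and its class. Recall that $E\simeq E\oplus E$. Since $E$ contains a complemented copy of $\ell_\infty$, it is isomorphic to its closed subspaces of finite codimension.

The \emph{conjugate} $\overline Z$ of a complex space $Z$ has the same addition and norm, and the scalar multiplication $(\lambda,z)\mapsto\bar\lambda z$. Complex Banach lattices and $C^*$-algebras have conjugate-linear isometric involutions. Hence every space isomorphic to one of them, in particular every complex $\cC$-space, is isomorphic to its conjugate.

\subsection{Matrices}
A \emph{matrix} is a bounded sequence $M=(M_i)_{i\in\omega}$ of rows $M_i\in\ell_1$. It acts on $\ell_\infty$ by $(Mf)(i)=M_i(f)$. It is a \emph{$c_0$-matrix} if its columns tend to zero. The $c_0$-matrices are exactly the operators on $c_0$, and each of them induces an operator on $E$. The norm of a $c_0$-matrix modulo compact operators is
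\[\|M\|_{\rm ess}=\limsup_i\|M_i\|.\]
A matrix is \emph{simple} if its entries are rational and all its rows and columns are finitely supported.

\begin{lemma}\label{trunc}
Let $M$ be a matrix such that $\limsup_i\|M_i|J\|\le\delta$ for every finite $J\sub\omega$. Then there is a simple matrix $M'$ with $\limsup_i\|M_i-M'_i\|\le\delta$. If $\delta=0$, then $\sup_i\|M_i-M_i'\|$ can moreover be made arbitrarily small.
\end{lemma}

\begin{proof}
Delete the first $l_i$ entries of $M_i$, where $l_i\to\infty$ slowly enough, and approximate what remains by finitely supported rational vectors.
\end{proof}

We shall need the theorem of Kalton and Roberts \cite[Theorem 4.1]{KR}.

\begin{theorem}\label{KR}
Let $\alpha$ be a real function on an algebra of sets such that $\alpha(\emptyset)=0$ and $|\alpha(A\cup B)-\alpha(A)-\alpha(B)|\le\delta$ for disjoint $A,B$. Then there is an additive function $\mu$ with $|\alpha(A)-\mu(A)|\le45\delta$ for every $A$.
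\end{theorem}

\subsection{Vector bundles}
Let $\bK$ be $\mathbb R$ or $\mathbb C$. A \emph{bundle} over a compact connected space $X$ is a continuous map $e$ from $X$ into the idempotent $N\times N$ matrices over $\bK$; its fibres are the spaces $\ran e(x)$. Bundles $e,e'$ are isomorphic if $e=ab$ and $e'=ba$ for some continuous matrix functions $a,b$. They are \emph{stably equivalent} if $e\oplus1_k$ and $e'\oplus1_l$ are isomorphic for some $k,l$. The stable equivalence classes form the reduced $K$-group $\wK_\bK(X)$, in which $-[e]=[1_N-e]$; see \cite{Ka}.

Throughout, $\Omega$ is the product of a countable list of all connected finite simplicial complexes, with a fixed metric $\rho$. Every connected finite complex $X$ is a retract of $\Omega$, so $\wK_\bK(X)$ embeds in $\wK_\bK(\Omega)$. It is therefore enough to consider bundles over $\Omega$.

\subsection{Open graphs}
An \emph{open graph} is a symmetric irreflexive open relation on a zero-dimensional separable metrizable space. A \emph{clique} is a set of pairwise adjacent vertices. A graph is \emph{countably chromatic} if its vertices can be covered by countably many independent sets. The following is due to Todor\v cevi\'c \cite[Theorem 4.4]{To}.

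\begin{theorem}\label{todor}
$[\sf CH]$ If an open graph is not countably chromatic, then some ccc poset of size $\omega_1$ forces that it has an uncountable clique.
\end{theorem}

\subsection{A forcing of Silver type}
Fix finite $2^{-n}$-dense sets $\Omega_n\sub\Omega$, each with at least two points. Let $\bS$ consist of the partial functions $p$ on $\omega$ such that $p(n)\in\Omega_n$ and the set $H(p)=\omega\sm\dom p$ of \emph{holes} is infinite. It is ordered by extension. We write $[p]$ for the compact set of total extensions of $p$ in $\prod_n\Omega_n$.

Let $V$ be the ground model, $g\in\prod_n\Omega_n$ the generic function and $W=V[g]$. Elements of $V$ are called \emph{old}.

\begin{lemma}\label{silver}
The forcing $\bS$ is proper, and the following hold.
\begin{enumerate}[(a)]
\item If $\dot f$ names an element of $\omega^\omega$, then densely many $p$ have this property: for every $m$ there is $n$ such that $p\cup(\gamma|n)$ decides $\dot f(m)$ for all $\gamma\in[p]$.
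\item Every element of $\omega^\omega$ in $W$ is bounded by an old one.
\item In $W$, the old points form a nonmeager subset of $2^\omega$, and hence also of $\omega^\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Properness and (a) come from the usual fusion argument for Silver forcing, see \cite{BJ}, and (b) follows from (a).

For a meager set in $W$ there are $y\in2^\omega$ and a partition of $\omega$ into intervals such that every point agreeing with $y$ on infinitely many intervals lies outside that set \cite[Theorem 2.2.4]{BJ}. By (b), the partition can be taken old. Take $p$ as in (a) for $y$. Choose holes $h_0<h_1<\dots$ of $p$ and fill all the other holes. If the $h_k$ grow fast enough, then for each $k$ there are $\prod_{j\le k}|\Omega_{h_j}|$ intervals, not used for smaller $k$, on which $y$ is decided by $g(h_0),\dots,g(h_k)$. Assigning one interval to each possibility, we get an old point which is forced to agree with $y$ on infinitely many intervals.
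\end{proof}

\section{The construction --- A model of set theory}

For $p,q\in\bS$ write $p\sub^*q$ if $p\sm q$ is finite. Write $p\sqsubseteq q$ if $\dom p\sm\dom q$ is finite and $\rho(p(n),q(n))\to0$ along $\dom p\cap\dom q$. With $p,q$ ranging over old conditions, put
\[G=\{p:p\sub^*q\text{ for some }q\sub g\},\qquad \wG=\{p:p\sqsubseteq q\text{ for some }q\sub g\}.\]
If $q$ is stronger than $p$ in one of these two preorders, then $p\cup(q|H(p))$ extends $p$ and is equivalent to $q$ in that preorder. Hence $G$ and $\wG$ are generic for the respective preorders, and
\[V\sub V[\wG]\sub V[G]\sub W.\]
The preorder $\sub^*$ is $\sigma$-closed. So the first three models have the same reals, and $G$ is countably directed in $V[G]$. \emph{The main results will hold in $V[\wG]$.} The two larger models are auxiliary.

Let $\pi=(\pi_n)$ be an old sequence of permutations of the sets $\Omega_n$. Then $\pi g$ is generic and $V[\pi g]=W$. We use two kinds of symmetry:
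\begin{enumerate}[--]
\item if almost all $\pi_n$ are the identity, then $\pi g$ gives the same $G$ as $g$;
\item if $\max_{x\in\Omega_n}\rho(x,\pi_nx)\to0$, then $\pi g$ gives the same $\wG$ as $g$.
\end{enumerate}

\begin{definition}
The principle $(*)$ says that $\bS$ forces the following: every open graph in $V[G]$ either has an uncountable clique in $V[G]$ or is countably chromatic in $W$.
\end{definition}

\begin{theorem}\label{model}
If {\sf ZFC} is consistent, then so is ${\sf ZFC}+(*)$.
\end{theorem}

\begin{proof}
Let $\Gamma$ be an open graph on $2^\omega$, let $\cX\sub\bS\times2^\omega$ and $p\in\bS$. Call the triple $(\Gamma,\cX,p)$ \emph{large} if $p$ forces that $\Gamma$ is not countably chromatic in $W$ on the set
\[\cX[G]=\{x:(r,x)\in\cX\text{ for some }r\in G\}.\]
Every subset of $2^\omega$ in $V[G]$ has this form. By density, it suffices to find a model in which every large triple has the following property:
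\begin{equation}\label{handled}
\parbox{0.8\textwidth}{there are $q\in\bS$ with $p\sub^*q$ and an uncountable $\Gamma$-clique contained in $\{x:(r,x)\in\cX\text{ for some }r\sub^*q\}$.}
\end{equation}

We first check that largeness is a first-order property in the structure $(H_{\omega_1},\in,\cX)$. Write $\Gamma=\bigcup_jU_j^0\times U_j^1$ with clopen $U^\iota_j$, and for $c\in2^\omega$ put $F_c=2^\omega\sm\bigcup_jU_j^{c(j)}$. Each $F_c$ is closed and independent, and every independent set is contained in one of them. By Lemma \ref{silver}(a), the triple fails to be large if and only if there are $q\supseteq p$ and continuous maps $c_k:[q]\to2^\omega$, $k\in\omega$, with this property: whenever $q'\supseteq q$, $(r,x)\in\cX$ and $r\sub^*q'$, there are $q''\supseteq q'$ and $k$ such that $x\in F_{c_k(\gamma)}$ for all $\gamma\in[q'']$. This statement quantifies only over reals.

Next, under {\sf CH}, one can force \eqref{handled} for a given large triple in three proper steps of size $\omega_1$. Force with $\bS$ below $p$; this preserves {\sf CH}. Add an uncountable clique in $\cX[G]$ by Theorem \ref{todor}. Finally, by the usual $\sigma$-centered poset, add an infinite set $H$ almost contained in $H(r)$ for all $r\in G$. Then $q=g|(\omega\sm H)$ witnesses \eqref{handled}, and it does so in every further extension preserving $\omega_1$.

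Start with a model of {\sf CH} and $\diamondsuit(\{\alpha<\omega_2:\operatorname{cf}\alpha=\omega_1\})$ and form a countable support iteration of length $\omega_2$. Whenever the diamond sequence gives a name for a triple which is large in the current model $V_\alpha$, perform these three steps. By the standard theory \cite{Sh}, the iteration is proper and $\omega_2$-cc, {\sf CH} holds in every $V_\alpha$ with $\alpha<\omega_2$, and no real appears for the first time at a stage of uncountable cofinality.

Let $(\Gamma,\cX,p)$ be large in the final model. For all $\alpha$ of cofinality $\omega_1$ in some club, $\cX\cap V_\alpha$ belongs to $V_\alpha$ and
\[(H_{\omega_1}^{V_\alpha},\in,\cX\cap V_\alpha)\prec(H_{\omega_1},\in,\cX).\]
At one such $\alpha$ the diamond sequence gives a name for $(\Gamma,\cX\cap V_\alpha,p)$. This triple is large in $V_\alpha$ by elementarity, so \eqref{handled} was forced for it. Then \eqref{handled} also holds for $(\Gamma,\cX,p)$.
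\end{proof}

\section{The construction --- Matrices representing operators}

From now on $V$ satisfies $(*)$. In this section the scalars are real, and we work in $W$. An operator $T\in V[G]$ on $E$ is defined on old vectors only, and we shall compare it with matrices from $W$. For an old $D\sub\omega$ and a $c_0$-matrix $M$ put
\[\|T-M\|_D=\sup\{\|Tf-Mf\|_E: f\text{ is old},\ \|f\|_\infty\le1,\ f=0\text{ off }D\}.\]
Note that
\begin{equation}\label{norm}
\|M\|_D=\limsup_i\|M_i|D\|.
\end{equation}
Indeed, if $0<r<\limsup_i\|M_i|D\|$, then the $f\in\{-1,1\}^D$ with $M_i(f)>r$ for infinitely many $i$ form a dense $G_\delta$ set. It contains an old point by Lemma \ref{silver}(c).

We use two notions of size for a family $\cD$ of old subsets of $\omega$ which is closed under old subsets. An \emph{array} in $D$ is an old sequence $(\cJ_t)_t$ of finite families of nonempty finite subsets of $D$ such that $|\cJ_t|\to\infty$ and all the sets involved are pairwise disjoint.

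\begin{definition}
The family $\cD$ is \emph{rich} if for every old sequence of pairwise disjoint nonempty finite sets, some member of $\cD$ contains infinitely many of them.

It is \emph{thick in $D$} if for every array $(\cJ_t)$ in $D$ there are an array $(\cJ'_t)$ with $\cJ'_t\sub\cJ_t$ and sets $D_1,\dots,D_k\in\cD$ such that each $\bigcup\cJ'_t$ is contained in one of the $D_j$.
\end{definition}

A family thick in $\omega$ is rich, and the intersection of two rich families is rich. A rich family has the defining property also for sequences from $W$: by Lemma \ref{silver}(b), there is an old partition into intervals each of which contains a term of the sequence. Thickness is transitive: if $\cD$ is thick in $D$ and $\cD'$ is thick in every member of $\cD$, then $\cD'$ is thick in $D$. To see this, treat separately the indices $t$ assigned to each $D_j$.

A \emph{tree} in $D$ is an old family $(J_s)_{s\in2^{<\omega}}$ of pairwise disjoint finite subsets of $D$. Its \emph{branches} are the almost disjoint sets $b_x=\bigcup_mJ_{x|m}$, for old $x\in2^\omega$.

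\begin{lemma}\label{tree}
Suppose that for every tree in $D$ there are old $x\in 2^\omega$ and $L\sub\omega$ such that $\bigcup_{m\in L}J_{x|m}$ and $\bigcup_{m\notin L}J_{x|m}$ belong to $\cD$. Then $\cD$ is thick in $D$.
\end{lemma}

\begin{proof}
Given an array, choose $m_t\to\infty$ with $m_t2^{m_t}\le|\cJ_t|$. Assign $m_t$ members of $\cJ_t$ to each $s\in2^{m_t}$, using no member twice. Let $J_s$ be the union of all the sets assigned to $s$. Take $x$ for this tree, and let $\cJ'_t$ consist of the members of $\cJ_t$ assigned to $x|m_t$.
\end{proof}

Fix an operator $T\in V[G]$ on $E$ with $\|T\|\le1$. In $V[G]$ choose, for every $A\sub\omega$, a representative
\[F(A)\in\prod_i\big(2^{-i}\mathbb Z\cap[-1,1]\big)\]
of $T1_A$. Unlike a Boolean homomorphism, $T$ need not preserve order or disjointness. We compensate for this by considering several disjoint sets at once.

\begin{definition}\label{good}
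An old set $D$ is \emph{$(r,\eps)$-good} if for some old $u:\omega\to\omega$ the following graph is countably chromatic in $W$. Its vertices are the old $r$-tuples of pairwise disjoint subsets of $D$. Tuples $(A_l)$ and $(A_l')$ are adjacent if for some $i$
\begin{equation}\label{adj}
A_l\cap u(i)=A'_l\cap u(i)\ \text{ and }\ |F(A_l)(i)-F(A'_l)(i)|>\eps\quad\text{for all }l\le r.
\end{equation}
\end{definition}

\begin{lemma}\label{step1}
For every $\eps>0$, the family of $(1,\eps)$-good sets is thick in $\omega$.
\end{lemma}

\begin{proof}
If $r\eps>8$, then $\omega$ is $(r,\eps/2)$-good. Indeed, for every tuple there is $n$ such that $\sum_l|F(A_l)(i)|\le2$ for $i\ge n$, and two tuples with the same $n$ and the same $F(A_1)|n$ are not adjacent. By transitivity it now suffices to prove, for all $r\ge1$ and $0<\eps'<\eps$: \emph{if $D$ is $(r+1,\eps')$-good, then the $(r,\eps)$-good sets are thick in $D$.}

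Let $u$ witness that $D$ is good, and fix a tree in $D$. Consider the old tuples $v=(x,d,A_1,\dots,A_r)$, where $d\sub b_x$ and the $A_l$ are pairwise disjoint subsets of $d$. Topologize them by these coordinates together with $F(A_1),\dots,F(A_r)$. Declare $v,v'$ adjacent if
\begin{enumerate}[(i)]
\item $x\ne x'$ and $A_1\cap d'=A_1'\cap d$;
\item for some $i$, \eqref{adj} holds and $d\cap u(i)=d'\cap u(i)$.
\end{enumerate}
For $x\neq x'$ the set $b_x\cap b_{x'}$ is finite and locally constant, so this is an open graph in $V[G]$.

Suppose it has an uncountable clique in $V[G]$. Let $B$ be the union of the sets $A_1$ over the clique. Then $B$ is old, and by (i) we have $B\cap d=A_1$ for every member. Passing to an uncountable subset, we find $n$ such that $F(A_1)|n$ is constant and
\[|F(B)(i)-F(A_1)(i)-F(B\sm d)(i)|<(\eps-\eps')/2\quad\text{for }i\ge n.\]
If $i$ witnesses (ii) for two members, then $i\ge n$. So $|F(B\sm d)(i)-F(B\sm d')(i)|>\eps'$, while $B\sm d$ and $B\sm d'$ agree below $u(i)$. Thus the tuples $(A_1,\dots,A_r,B\sm d)$ form an uncountable clique in the graph of Definition \ref{good} for $(r+1,\eps')$, a contradiction.

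By $(*)$, the vertices are covered in $W$ by independent sets $X_k$, $k\in\omega$. The \emph{$n$-pattern} of $v$ consists of $d\cap n$, all $A_l\cap n$ and all $F(A_l)|n$. For all $k,n$ and each of the finitely many $n$-patterns occurring in $X_k$, choose a representative in $X_k$. Pick an old $x$ which is not the first coordinate of any representative. By Lemma \ref{silver}(b) there are old increasing sequences $(m_j)$ and $(n_j)$, with $m_0=0$, such that
\begin{enumerate}[--]
\item $J_{x|m}\sub n_j$ for $m<m_j$;
\item $x''|m_{j+1}\ne x|m_{j+1}$ whenever $(x'',\dots)$ represents an $n_j$-pattern in some $X_k$ with $k\le n_j$.
\end{enumerate}
Fix a parity, and let $d$ be the union of the $J_{x|m}$ with $m\in[m_j,m_{j+1})$ and $j$ of that parity. By Lemma \ref{tree}, it remains to show that $d$ is $(r,\eps)$-good.

Let $u'(i)$ be the first $n_j>\max(i,u(i))$ with $j$ of the other parity. Colour a tuple $(A_l)$ in $d$ by a pair $(k,F(A_1)|k)$ such that $(x,d,(A_l))\in X_k$. Suppose that $(A_l)$ and $(A'_l)$ have the same colour and satisfy \eqref{adj} at $i$, with $u'$ in place of $u$. Then $k\le i<n_j=u'(i)$. Let $v''=(x'',d'',(A_l''))\in X_k$ represent the $n_j$-pattern of $(x,d,(A_l))$. The set $d$ misses the levels in $[m_j,m_{j+1})$, so $d\cap d''\sub n_j$. Below $n_j$ we have $d''=d$ and $A_l''=A_l=A_l'$, and also $F(A''_l)(i)=F(A_l)(i)$. Hence $v''$ is adjacent to $(x,d,(A'_l))\in X_k$, which is impossible.
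\end{proof}

\begin{lemma}\label{step2}
There is an absolute constant $C$ such that every tree in a $(1,\eps)$-good set $D$ has a branch $b$ with $\|T-M\|_b\le C\eps$ for some $c_0$-matrix $M\in W$.
\end{lemma}

\begin{proof}
We may assume that all branches are infinite. Let $u$ and the independent sets $X_k$ witness that $D$ is good. Put $\Psi_k(A)(i)=F(A')(i)$, where $A'\in X_k$ agrees with $A$ below $u(i)$ and is chosen depending only on $i$ and $A\cap u(i)$. If there is no such $A'$, put $\Psi_k(A)(i)=0$. Then $\Psi_k:\cP(D)\to[-1,1]^\omega$ is continuous, and $\|F(A)-\Psi_k(A)\|_\infty\le\eps$ for $A\in X_k$.

\smallskip
\noindent{\sc Claim.} \emph{Let $\delta\ge\eps$. Let $Y,Y'$ be nonmeager sets of old points of $\cP(D)$, on which $F$ is uniformly within $\delta$ of continuous maps $\Phi,\Phi':\cP(D)\to\mathbb R^\omega$, respectively. Then there are $n$ and $s,s'\sub D\cap n$ such that $\{A\in Y:A\cap n=s\}$ is nonmeager and the maps $\alpha(A)=\Phi(s\cup A)-\Phi(s)$, $\alpha'(A)=\Phi'(s'\cup A)-\Phi'(s')$ satisfy}
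\begin{equation}\label{pexider}
|\alpha(A)(i)+\alpha'(B)(i)-\alpha(A\cup B)(i)|\le10\delta
\end{equation}
\emph{for $i\ge n$ and disjoint $A,B\sub D\sm n$. In particular, $|\alpha'(B)(i)-\alpha(B)(i)|\le10\delta$.}

\smallskip
Indeed, by the linearity of $T$, every pair $(A,B)\in Y\times Y'$ satisfies, for some $k,l,n$, the closed condition
\[|\Phi(A)(i)+\Phi'(B)(i)-\Psi_k(A\cup B)(i)-\Psi_l(A\cap B)(i)|\le5\delta\quad\text{for all }i\ge n.\]
The set $Y\times Y'$ is nonmeager by the Kuratowski--Ulam theorem. So, increasing $n$ if necessary, one of these conditions holds on a rectangle $\{A\cap n=s\}\times\{B\cap n=s'\}$ whose intersection with $Y\times Y'$ is nonmeager. The pairs $(s\cup A,s'\cup B)$ and $(s\cup A\cup B,s')$ have the same union and intersection, and subtracting their inequalities gives \eqref{pexider}.

\smallskip
Some $X_k$ is nonmeager. Apply the Claim with $Y=Y'=X_k$, $\Phi=\Phi'=\Psi_k$ and $\delta=\eps$. For $i\ge n$, the function $\alpha(\cdot)(i)$ depends on finitely many coordinates and is additive up to $20\eps$. By Theorem \ref{KR} it is within $900\eps$ of a finitely supported measure $M_i$ on $D\sm n$. Put $M_i=0$ for $i<n$. This defines a matrix $M$. Fixing also the value of $F(A)|n$, we obtain $z_0\in\ell_\infty$ and a nonmeager set $Y_0\sub X_k$ such that
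\[\|F(A)-M1_A-z_0\|_\infty\le\delta:=901\eps\quad\text{for }A\in Y_0.\]

For old $A\sub D$ let $R(A)=T1_A-M1_A\in E$. The function $R$ is bounded and additive. We show that its range is close to a countable set. Let $Y$ consist of those old $A$ for which $R(A)$ is at distance greater than $11\delta$ from every $\Psi_l(s)-M1_s$, where $l\in\omega$ and $s\sub D$ is finite. If some $Y\cap X_l$ were nonmeager, we could apply the Claim to it and $Y_0$, with $\Phi=\Psi_l$ and $\Phi'(A)=M1_A+z_0$. Then $\alpha'(B)=M1_B$, so some $A\in Y\cap X_l$ would satisfy $\|\Psi_l(A)-\Psi_l(s)-M1_{A\sm s}\|_E\le10\delta$, where $s=A\cap n$. This contradicts $A\in Y$. Hence $Y$ is meager.

As in Lemma \ref{silver}, take $y\sub D$ and an old partition of $D$ into finite sets $I_j$ such that no member of $Y$ agrees with $y$ on infinitely many $I_j$. By Lemma \ref{silver}(c), some old $B\sub D$ agrees with $y$ on $I_j$ for infinitely many even and infinitely many odd $j$. Given an old $A$, let $A'$ follow $A$ on the even blocks and $B$ on the odd ones, and let $A''$ do the opposite. Then $A',A''\notin Y$ and $R(A)=R(A')+R(A'')-R(B)$. So every $R(A)$ is within $\eta=22\delta$ of a point of a fixed countable set $\{z_m:m\ge1\}\sub E$.

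Take norm-one functionals $\varphi_m$ with $\varphi_m(z_m)=\|z_m\|$, and put $\mu_m=\varphi_m\circ R$. Then
\[\|R(A)\|\le\sup_m|\mu_m(A)|+2\eta.\]
Define $\lambda_m\in\ell_1(D)$ by $\lambda_m(j)=\mu_m(\{j\})$. The bounded additive function $\mu_m-\lambda_m$ vanishes on finite sets. So it vanishes on all old subsets of all but countably many branches. Fix a branch $b$ on which this holds for every $m$. The closed sets
\[\{A\sub b:|\lambda_m(A)-\varphi_m(z_l)|\le\eta\text{ for all }m\},\qquad l\ge1,\]
cover the old subsets of $b$, so one of them has interior in $\cP(b)$. Hence there is $n$ such that $\sup_m|\lambda_m(A)|\le2\eta$ for $A\sub b\sm n$. It follows that $\|R(A)\|\le4\eta$ for old $A\sub b\sm n$.

Since $T1_A=0$ for finite $A$, we get $\limsup_i\|M_i|J\|\le8\eta$ for finite $J\sub b\sm n$. Apply Lemma \ref{trunc} to the matrix with rows $M_i|(b\sm n)$. The resulting simple matrix $M'$ satisfies $\|T1_A-M'1_A\|\le12\eta$ for old $A\sub b$. Therefore $\|T-M'\|_b\le24\eta$.
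\end{proof}

The next lemma describes how a matrix can depend on $g$. It will be used again in Section 5. We write $M[g]$ for the value of a name $\dot M$ at the generic $g$.

\begin{lemma}\label{local}
Let $\eps>0$. Suppose that $p_0$ forces that $\dot M$ is a $c_0$-matrix and that $\|M[g]-M[g']\|_{\rm ess}\le\eps$ for all $g'\in[p_0]$ differing from $g$ in finitely many places. Then there are $p\supseteq p_0$, pairwise disjoint finite sets $I_h$ for $h\in H(p)$, and an old family of finitely supported rational vectors
\[m_i\quad\big(i\notin\textstyle\bigcup_hI_h\big),\qquad m_i(x)\quad(i\in I_h,\ x\in\Omega_h),\]
with the following properties.
\begin{enumerate}[(i)]
\item For every $i$, $p$ forces that $M[g]_i$ is within $3\eps$ of $m_i$ or of $m_i(g(h))$, respectively.
\item Vectors attached to different holes have disjoint supports, and each integer lies in only finitely many of the supports.
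\end{enumerate}
\end{lemma}

\begin{proof}
Let $\dot M'$ name a simple matrix with $\sup_i\|M_i-M_i'\|\le\eps$. By Lemma \ref{silver}(a,b) there are $p\supseteq p_0$ and an old sequence $0=n_{-1}=n_0<n_1<\dots$ such that, for $i\in[n_k,n_{k+1})$ and $w(i)=[n_{k-1},n_{k+2})$,
\begin{enumerate}[--]
\item $p$ forces $\|M[g]_i-M[g']_i\|\le2\eps$ for all $g'\in[p_0]$ differing from $g$ only below $n_{k-1}$;
\item $p$ forces that $M'[g]_i$ is supported in $w(i)$;
\item $p\cup(\gamma|n_{k+2})$ decides $\dot M'_i$ for every $\gamma\in[p]$.
\end{enumerate}
Extend $p$ so that distinct holes lie in intervals $[n_k,n_{k+1})$ whose indices differ by at least $5$. Put $I_h=\{i:h\in w(i)\}$ and fix an old $\gamma\in[p]$. Let $m_i$ be the value of $\dot M'_i$ decided by $p\cup(\gamma|n_{k+2})$. Define $m_i(x)$ in the same way after changing $\gamma(h)$ to $x$. Then (ii) holds. For (i), compare a generic $g\supseteq p$ with the $g'$ which follows $\gamma$ below $n_{k-1}$ and $g$ elsewhere. The row $M'[g']_i$ is $m_i$ or $m_i(g(h))$, respectively.
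\end{proof}

Let $\cD_\eps$ be the family of old sets $D$ such that $\|T-M\|_D\le\eps$ for some \emph{old} simple matrix $M$. It belongs to $V[G]$.

\begin{lemma}\label{step3}
For every $\eps>0$, the family $\cD_\eps$ is thick in $\omega$.
\end{lemma}

\begin{proof}
By Lemmas \ref{tree}, \ref{step1} and \ref{step2}, it suffices to show that $D\in\cD_{23\eps}$ whenever $\|T-M\|_D\le\eps$ for some $c_0$-matrix $M\in W$. We may assume that the rows of $M$ are supported in $D$. Take a name for $T$ which depends only on $G$, and any $p_0$ forcing these properties of $\dot M$. We find an extension of $p_0$ forcing $D\in\cD_{23\eps}$.

Finite changes of $g$ do not change $T$. So, by \eqref{norm}, Lemma \ref{local} applies with $2\eps$ in place of $\eps$. Restrict the resulting vectors to $D$. For $h\in H(p)$ let
\[\delta_h=\max\{\|m_i(x)-m_i(x')\|:i\in I_h,\ x,x'\in\Omega_h\},\]
attained at $i_h,x_h,x_h'$. As the supports are disjoint, there is an old $f$, supported in $D$ and bounded by $1$, such that $(m_{i_h}(x_h)-m_{i_h}(x'_h))(f)=\delta_h$ for all $h$.

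Choose $q\supseteq p$, an old $y\in\ell_\infty$ and $n$ such that $q$ forces that $Tf=y$ and that $|y(i)-M[g]_i(f)|\le2\eps$ for $i\ge n$. At a hole $h$ of $q$, every value of $g(h)$ is possible. So for large $h\in H(q)$ we have $|y(i_h)-m_{i_h}(x)(f)|\le8\eps$ for all $x\in\Omega_h$, and hence $\delta_h\le16\eps$. Take an old $\gamma\in[q]$, and let $M'$ have the rows $m_i$ and $m_i(\gamma(h))$. Then $M'$ is an old simple matrix, and $q$ forces $\|M[g]-M'\|_{\rm ess}\le22\eps$.
\end{proof}

We now glue these old matrices into a single one.

\begin{lemma}\label{step4}
For $0<\eps<1$ there is a $c_0$-matrix $M^*\in W$ such that the family $\{D:\|T-M^*\|_D\le15\eps\}$ is rich.
\end{lemma}

\begin{proof}
Let $X$ be the set of old pairs $v=(D,M)$, where $M$ is simple, $\sup_i\|M_i\|\le2$ and $\|T-M\|_D\le\eps$. Give it the product topology, with $\mathbb Q$ discrete. By \eqref{norm}, every $D\in\cD_\eps$ occurs in such a pair.

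A \emph{record} of size $N$ is a list $\tau$ of $N$ entries $(i,J,a^0,a^1)$. Here $i\in\omega$, the sets $J$ are finite and pairwise disjoint, and $a^0,a^1\in\mathbb Q^J$ satisfy $\|a^\iota\|_1\le2$ and $\|a^0-a^1\|_1>7\eps$. For $\iota\in\{0,1\}$, the pair $(D,M)$ \emph{realizes} $(\tau,\iota)$ if $J\sub D$ and $M_i|J=a^\iota$ for all entries of $\tau$.

Enumerate the finite sequences of pairs $(\tau,\iota)$, without repetition, as $(s_t)_{t\in\omega}$. Fix integers $N_t>t+2^{t+3}t^3/\eps$. Let $\Lambda$ be the space of infinite sequences $z$ of such pairs in which the record of $z(n)$ has size $N_t$ whenever $z|n=s_t$. It is a copy of $\omega^\omega$. Define an open graph in $V[G]$ on the old points of $\Lambda\times X$: the vertices $(z,v)$ and $(z',v')$ are adjacent if $z\ne z'$ and, at the first $n$ where they differ, $z(n)$ and $z'(n)$ have the same record, $v$ realizes $z(n)$ and $v'$ realizes $z'(n)$.

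Suppose that there is an uncountable clique in $V[G]$. Call $t$ \emph{splitting} if $s_t$ is the longest common initial segment of the $z$-coordinates of two members. All members extending such an $s_t$ continue with the same record $\tau_t$. In particular the branching is at most binary, so every infinite part of the clique has infinitely many splitting indices.

Going through the splitting $t$ in increasing order, select $t$ entries of $\tau_t$ as follows. The vectors $a^0-a^1$ selected earlier have total mass at most $4t^2$. Take the $t$ entries whose sets $J$ carry the least of that mass; together they carry at most $4t^3/N_t\le2^{-t-1}\eps$. Now remove from each selected $J$ all the sets selected later. The remaining sets $J'$ are pairwise disjoint and satisfy
\begin{equation}\label{six}
\|(a^0-a^1)|J'\|>6\eps.
\end{equation}
They form an array, since $V[G]$ has no new reals. Lemma \ref{step3} gives a subarray and pairs $(D_j,M^j)\in X$, $j\le k$, as in the definition of thickness. By \eqref{norm} and simplicity, for every $(D,M)\in X$ there is $n$ such that
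\[\|(M_i-M^j_i)|(D\cap D_j\sm n)\|\le3\eps\quad\text{for all }i\in\omega\text{ and }j\le k.\]
Infinitely many members of the clique share the same $n$. Two of them split at an index $t$ for which the subarray has a set $J'\sub D_j\sm n$, for some $j$. They realize $(\tau_t,0)$ and $(\tau_t,1)$, which contradicts \eqref{six}.

By $(*)$, the vertices are covered in $W$ by independent sets $Y_k$. For a node $s_t$ of the tree of $\Lambda$, let $X_{k,t}$ be the set of $v\in X$ such that every immediate successor of $s_t$ extends to some $z$ with $(z,v)\in Y_k$. These sets cover $X$. Otherwise, for some $v$, all the sets $\{z:(z,v)\in Y_k\}$ would be nowhere dense, contrary to Lemma \ref{silver}(c). Since $Y_k$ is independent, no two members of $X_{k,t}$ realize the two sides of a record of size $N_t$.

For one of these sets, say $X'=X_{k,t}$, the old subsets of the first coordinates of its members form a rich family $\cD'$. Otherwise we would have countably many sequences witnessing the failures. A disjoint sequence whose $n$th term contains a term of each of the first $n$ of them would show that $\cD_\eps$ is not rich.

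By richness, there is $n_0$ such that $[n_0,m)\in\cD'$ for all $m$. Choose $(D^m,M^m)\in X'$ with $[n_0,m)\sub D^m$, and let the matrix $M^\infty$ be an entrywise cluster point of the $M^m$. Let $(D,M)\in X'$. There cannot be $N_t$ disjoint finite sets $J\sub D\sm n_0$ with $\sup_i\|(M_i-M_i^\infty)|J\|>7\eps$, for the same would then hold with some $M^m$ in place of $M^\infty$ and all $J\sub D^m$. Hence for some $n$
\begin{equation}\label{seven}
\sup_i\|(M_i-M_i^\infty)|(D\sm n)\|\le7\eps.
\end{equation}
The matrices $M$ have finitely supported columns. So \eqref{seven} and richness exclude an infinite disjoint sequence of finite sets $J$ with $\limsup_i\|M_i^\infty|J\|>7\eps$. After deleting finitely many columns of $M^\infty$, we can therefore apply Lemma \ref{trunc} with $\delta=7\eps$. The resulting matrix $M^*$ satisfies $\|T-M^*\|_D\le15\eps$ for all $D\in\cD'$.
\end{proof}

\begin{definition}
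A $c_0$-matrix $M\in W$ \emph{represents} an operator $T$ on the old $E$ if the family $\{D:\|T-M\|_D\le\eps\}$ is rich for every $\eps>0$.
\end{definition}

This notion refers to $V$ and $W$, but not to the particular generic $g$.

\begin{theorem}\label{lifting}
$[(*)]$ Every operator $T\in V[G]$ on $E$ is represented by a $c_0$-matrix in $W$, unique up to a compact perturbation. If $M,M'$ represent $T,T'$, then $M\pm M'$ represents $T\pm T'$ and $M'M$ represents $T'T$.
\end{theorem}

\begin{proof}
If $\|M\|_{\rm ess}>r>\eps$, then there are distinct rows $i_n$ and disjoint finite sets $J_n$ with $\|M_{i_n}|J_n\|>r$. By \eqref{norm}, the family $\{D:\|M\|_D\le\eps\}$ is then not rich. Since rich families are closed under finite intersections, this gives uniqueness. It also shows that the matrices of Lemma \ref{step4}, for $\eps=1/n$, form a Cauchy sequence modulo compact operators. Its limit represents $T$. The statement about sums is clear.

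For products we may assume that $M$ is simple. Fix $\eps>0$ and an old disjoint sequence $(J_n)$. By Lemma \ref{silver}(b), there is an old partition into intervals $I_k$, each containing some $J_n$, such that the columns of $M$ indexed by $I_k$ are supported in $I_{k-1}\cup I_k\cup I_{k+1}$. Take an old $D'$ with $\|T-M\|_{D'}\le\eps$ and $\|T'-M'\|_{D'}\le\eps$ which contains infinitely many of the sets $I_{3k}\cup I_{3k+1}\cup I_{3k+2}$. Let $D$ be the union of the corresponding middle intervals; it contains infinitely many $J_n$.

Let $f$ be old, supported in $D$ and bounded by $1$. Then $Mf$ is supported in $D'$. So the old vector $f'=1_{D'}\cdot Tf$ is within $\eps$ of both $Tf$ and $Mf$ in $E$. Comparing $T'Tf$, $T'f'$, $M'f'$ and $M'Mf$ in turn, we get
\[\|T'T-M'M\|_D\le(\|T'\|+\|T\|+\|M'\|)\eps.\qedhere\]
\end{proof}

An operator on the complex $E$ has the form $T_1+iT_2$ with $T_1,T_2$ real, and we represent it by $M_1+iM_2$. Thus Theorem \ref{lifting} holds for both fields of scalars. Identifying $\omega\times N$ with $\omega$, we also apply it to operators between finite powers of $E$.

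\section{The construction --- Complemented subspaces of $\ell_\infty/c_0$}

We work in $V[\wG]$, with scalars $\bK$. By genericity, $\cU=\{H(p):p\in\wG\}$ is a nonprincipal ultrafilter. It is a $P$-point because $G$ is countably directed.

View $E^N$ as the space of bounded $\bK^N$-valued sequences modulo null sequences. Let $E^N_0$ be the subspace of those tending to $0$ along $\cU$; it is a complement of the constants. Every $f\in E^N_0$ has a representative vanishing on $H(p)$ for some $p\in\wG$. For a continuous matrix function $a$ on $\Omega$ with $N$ columns, put
\[(P_af)(n)=\begin{cases}a(p(n))f(n)&\text{if }n\in\dom p,\\ 0&\text{otherwise.}\end{cases}\]
The class of $P_af$ does not depend on the choices, since any two members of $\wG$ are asymptotic on their common domain. Let $P_a$ vanish on the constants. Then $P_a$ is a bounded operator and $P_aP_b=P_{ab}$.

\begin{definition}
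For a bundle $e$ over $\Omega$, let $Z(e)$ be the range of the projection $P_e$. It is a complemented subspace of $E^N\simeq E$.
\end{definition}

In $W$, let $e(g)$ be the block diagonal projection on $c_0(\bK^N)$ with blocks $e(g(n))$. It agrees with $P_e$ on old vectors supported in a set outside $\cU$. Such sets give a rich family, so \emph{$e(g)$ represents $P_e$.}

\begin{lemma}\label{index}
$[(*)]$ If $Z(e)\simeq E$ in $V[\wG]$, then $e$ is stably equivalent to a trivial bundle.
\end{lemma}

\begin{proof}
In $V[\wG]$ there are operators $T:E^N\to E$ and $S:E\to E^N$ with $TS=1$ and $ST=P_e$. Let $M,M'$ represent them. By Theorem \ref{lifting}, $MM'=1$ and $M'M=e(g)$ modulo compact operators. So $M$ is a Fredholm operator from $\ran e(g)$ to $c_0$. The two shifts induce automorphisms of $E$ and represent them. Composing $T$ with a power of a shift, we may assume that the index is zero. After a compact perturbation, $M$ maps $\ran e(g)$ isomorphically onto $c_0$.

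Take a name for $T$ which depends only on $\wG$. Choose $p_0$ and $C\ge1$ such that $p_0$ forces:
\begin{equation}\label{forced}
\parbox{0.8\textwidth}{$M[g]$ represents $T$, has norm at most $C$, and maps $\ran e(g)$ onto $c_0$ with an inverse of norm at most $C$.}
\end{equation}
Let $\pi$ be an old sequence of permutations which are the identity on $\dom p_0$ and satisfy $\max_x\rho(x,\pi_nx)\to0$. If $g\supseteq p_0$ is generic, then so is $\pi g\supseteq p_0$, and it gives the same $W$ and the same $T$. By the uniqueness in Theorem \ref{lifting},
\begin{equation}\label{invariance}
M[g]-M[\pi g]\text{ is compact.}
\end{equation}

Fix $\eps>0$ with $26C\eps<1$. By \eqref{invariance}, Lemma \ref{local} applies; its proof is the same for complex entries. Let $p$, $I_h$ and $m_i(x)$ be as there, and put
\[\eta_h=\max\{\|m_i(x)-m_i(x')\|:i\in I_h,\ x,x'\in\Omega_h,\ \rho(x,x')\le2^{2-h}\}.\]
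We claim that $\eta_h\le7\eps$ for infinitely many $h\in H(p)$. Suppose not, and let the maxima be attained at $i_h,x_h,x_h'$. Let $\pi_h$ exchange $x_h$ and $x'_h$ for $h\in H(p)$, the other $\pi_n$ being the identity. A generic $g\supseteq p$ has $g(h)=x_h$ for infinitely many $h\in H(p)$. For large such $h$ we get $\|M[g]_{i_h}-M[\pi g]_{i_h}\|>\eps$, contrary to \eqref{invariance}.

Fix a hole $h$ with $\eta_h\le7\eps$, so large that $\|e(z)-e(x)\|<1/(2C^2)$ whenever $\rho(z,x)<2^{1-h}$. Take a generic $g\supseteq p$. For $x\in\Omega_h$, let $g_x$ be $g$ with the value at $h$ changed to $x$, and put $A_x=M[g_x]$. We have
\[\ran e(g_x)=\ran e(x)\oplus Y,\]
where $Y$ does not depend on $x$. Each $g_x$ is generic and extends $p$, so \eqref{forced} holds for it. The differences $A_x-A_{x'}$ are compact by \eqref{invariance}, and
\[\|A_x-A_{x'}\|\le13\eps\quad\text{if }\rho(x,x')\le2^{2-h}.\]

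Let $(\lambda_x)_{x\in\Omega_h}$ be a partition of unity on $\Omega$ subordinate to the open balls of radius $2^{1-h}$ about the points $x$. Define the norm-continuous family
\[A(z)=\sum_x\lambda_x(z)A_x:\bK^N\oplus Y\to c_0,\qquad z\in\Omega.\]
Given $z$, pick $x$ with $\lambda_x(z)>0$. The operator $J=e(z)\oplus1_Y$ maps $\ran e(x)\oplus Y$ isomorphically onto $\ran e(z)\oplus Y$. On the first of these spaces,
\[\|A(z)J-A_x\|\le13\eps+C\|e(z)-e(x)\|<1/C.\]
Hence $A(z)$ is an isomorphism of $\ran e(z)\oplus Y$ onto $c_0$, and the inverses are uniformly bounded.

Fix $z_0$, let $Q$ be the projection of $\bK^N\oplus Y$ onto $Y$, and let $R_n$ be the projection of $c_0$ onto the coordinates $\ge n$. The operators $A(z)-A(z_0)Q$ form a compact set of compact operators. So for large $n$, every
\[B(z)=A(z)-R_n\big(A(z)-A(z_0)Q\big)\]
is still an isomorphism of $\ran e(z)\oplus Y$ onto $c_0$. Now $R_nB(z)=R_nA(z_0)Q$. Thus, with $Y_0=Y\cap\ker R_nA(z_0)$, the operator $B(z)$ maps $\ran e(z)\oplus Y_0$ isomorphically onto $\ker R_n=\bK^n$. Consequently $k=\dim Y_0$ is finite, and $e\oplus1_k$ is isomorphic to $1_n$.

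We have proved this in $W$. The existence of continuous matrix functions $a,b$ with $ab=e\oplus1_k$ and $ba=1_n$ is a $\Sigma^1_1$ statement, so it holds in $V$ as well.
\end{proof}

\begin{theorem}\label{classification}
$[(*)]$ In $V[\wG]$, the following hold for all nonzero bundles $e,e'$ over $\Omega$.
\begin{enumerate}[(a)]
\item $Z(1_N)\simeq\ell_\infty/c_0$ and $Z(e\oplus e')\simeq Z(e)\oplus Z(e')$. For complex scalars, $\overline{Z(e)}\simeq Z(\bar e)$.
\item $Z(e)$ and $\ell_\infty/c_0$ are isomorphic to complemented subspaces of each other.
\item $Z(e)\simeq Z(e')$ if and only if $[e]=[e']$ in $\wK_\bK(\Omega)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The space $Z(1_N)=E^N_0$ has finite codimension in $E^N$. The rest of (a) is immediate from the definition.

For (b), take $p\in\wG$ with infinite domain and an infinite $D\sub\dom p$ along which $p$ converges to some $x\in\Omega$. Multiplication by $1_D$ projects $Z(e)$ onto a copy of $E^r$, where $r$ is the rank of $e(x)$. As $\Omega$ is connected, $r\ge1$. In particular $Z(e)\simeq Z(e)\oplus E$.

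If $e=ab$ and $e'=ba$, then $P_a$ and $P_b$ are mutually inverse isomorphisms between $Z(e')$ and $Z(e)$. Together with $Z(e)\simeq Z(e\oplus1_k)$, this gives one implication in (c). Conversely, let $Z(e)\simeq Z(e')$, where $e'$ has size $N\times N$. Then
\[Z\big(e\oplus(1_N-e')\big)\simeq Z(e')\oplus Z(1_N-e')\simeq E_0^N\simeq E,\]
and Lemma \ref{index} gives $[e]-[e']=0$.
\end{proof}

\begin{theorem}\label{main}
If {\sf ZFC} is consistent, then it is consistent that the complex space $\ell_\infty/c_0$ is isomorphic to $Z\oplus\overline Z$, where $Z\not\simeq\overline Z$. Neither $Z$ nor $\overline Z$ is isomorphic to a $C(K)$-space, a Banach lattice or a $C^*$-algebra.
\end{theorem}

\begin{proof}
Take $V$ from Theorem \ref{model} and work in $V[\wG]$. The class of the Hopf line bundle generates $\wK_{\mathbb C}(S^2)=\mathbb Z$, and conjugation acts on this group as multiplication by $-1$; see \cite{Ka}. Let $e$ be the pull-back of that bundle to $\Omega$, and put $Z=Z(e)$. Then $[e\oplus\bar e]=0$ and $[e]\ne[\bar e]$. Apply Theorem \ref{classification} and the remarks in \S\ref{conj}.
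\end{proof}

\section{Properties of complemented subspaces of $\ell_\infty/c_0$}

Other $K$-groups give other phenomena. The next two statements hold in the same model $V[\wG]$. The first shows in particular that $\ell_\infty/c_0$ fails the Schroeder--Bernstein property there and is not primary, for either field of scalars.

\begin{proposition}
For both fields of scalars and every $m\ge2$, there is a complemented subspace $Y$ of $\ell_\infty/c_0$, containing a complemented copy of $\ell_\infty/c_0$, such that $Y^m\simeq\ell_\infty/c_0$ and, for $k,l\ge1$,
\[Y^k\simeq Y^l\iff k\equiv l\pmod m.\]
There is also such a subspace whose finite powers are pairwise non-isomorphic.
\end{proposition}

\begin{proof}
For both fields, $\wK_\bK(S^4)=\mathbb Z$ and $\wK_\bK(S^3)=0$. So the complex obtained by attaching a $4$-cell to $S^3$ along a map of degree $m$ has reduced $K$-group $\mathbb Z/m$. Apply Theorem \ref{classification} to generators of $\mathbb Z/m$ and of $\wK_\bK(S^4)$.
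\end{proof}

Kalton observed that a real space whose complexification is primary has at most one complex structure; see \cite{FG}. So under {\sf CH} the real space $\ell_\infty/c_0$ has exactly one. This, too, is undecidable.

\begin{proposition}
There are infinitely many pairwise non-isomorphic complex Banach spaces which are not $\cC$-spaces but are isomorphic, as real spaces, to the real $\ell_\infty/c_0$.
\end{proposition}

\begin{proof}
Let $Z$ be as in Theorem \ref{main}. The spaces $Z^{2n}$, $n\ge1$, and their conjugates are pairwise non-isomorphic by Theorem \ref{classification}. The real space underlying $Z(e)$ is the space attached to the real bundle underlying $e$. Since $\wK_{\mathbb R}(S^2)=\mathbb Z/2$, the real bundle corresponding to $Z^{2n}$ is stably trivial.
\end{proof}

Conjugation gives no obstruction over the reals, and we do not know whether some real $Z(e)$ fails to be a $\cC$-space. A generator of $\wK_{\mathbb R}(S^4)$ is a natural candidate. We also do not know whether the first question in Problem \ref{problem} has a negative answer in {\sf ZFC}.

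\end{document}
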